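\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}

\title{Cut-offs along the Ricci flow and strong uniqueness on three-manifolds of bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Ricci flow on a three-manifold whose initial metric has bounded curvature coincides with Shi's solution. Nothing is assumed about the curvature at positive times, the injectivity radius, the volume or the topology. The proof localizes Perelman's entropy by means of a potential, and uses the heat kernel to carry local coverings of the initial manifold along the flow. It also gives a uniqueness criterion in every dimension, which we apply to collapsing torus bundles.
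\end{abstract}

\section*{Introduction.}

A solution of the heat equation on $\R^n$ is not determined by its initial values unless its growth is restricted. Some nonlinear diffusions behave better. For the fast diffusion equation no growth condition is needed, and the proof rests on cut-off functions with small Laplacian \cite{HerreroPierre}. For the Ricci flow
\[
\partial_t g=-2\Ric,\qquad g(0)=g_0,
\]
the natural condition at infinity is that every metric $g(t)$ be complete. If $g_0$ is complete and has bounded curvature, Shi \cite{Shi} constructed a complete solution of bounded curvature, and Chen and Zhu \cite{ChenZhu} proved that it is unique in that class. The \emph{strong uniqueness} problem asks whether it is the only complete solution.

Chen \cite{Chen} answered this affirmatively for three-manifolds of bounded nonnegative sectional curvature. He also treated three-manifolds of bounded curvature under the a priori assumption $g(t)\geq C^{-1}g_0$. Topping \cite{Topping2} proved uniqueness on all surfaces. Lee \cite{Lee} proved it among flows with $|\Rm|\leq C/t$, and deduced strong uniqueness for noncollapsed three-manifolds with $\Ric\geq0$. Recently Huang and Peng \cite{HP1,HP2} extended Perelman's pseudolocality theorem to all complete flows. They obtained strong uniqueness in every dimension when the initial injectivity radius is bounded below, and for flat initial metrics. For uniqueness among Chern--Ricci flows see \cite{HP3}.

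For general collapsed initial metrics the problem has remained open, even in dimension three. Passing to the universal cover does not remove the collapse, as the product of a line and a plane with a cusp shows. Nor can a purely local argument succeed. If a flat cylinder of circumference $\varepsilon$ is closed off by a small cap, the cap travels along it at a speed of order $1/\varepsilon$. Such a cap can even enter a hyperbolic cusp from infinity \cite{Topping1}. One has to exclude that something similar happens in a complete flow.

Our main result, Theorem \ref{thm:main}, settles the problem in dimension three: \emph{strong uniqueness holds for every complete three-manifold of bounded curvature.} In higher dimensions we prove a sufficient condition which allows collapse; the general case is not settled here.

The starting point is an idea of Bianchi and Setti \cite{BS}, who build on Schoen and Yau. To obtain cut-offs without a bound on the injectivity radius, they put the distance function into the potential of an equation $\Delta\omega=V(r)\omega$. A weighted integral estimate makes $\omega$ decay, and a Li--Yau estimate which allows for the potential controls its derivatives. We do the same with the conjugate heat equation, with Perelman's Harnack inequality in the role of the Li--Yau estimate. The resulting cut-off works on any covering of a space-time ball. It shows that the curvature is controlled as long as the short geodesic loops of $g_0$ do not become contractible in such a ball.

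The main new step is to prevent this contraction. The heat kernel provides a coarsely Lipschitz retraction of space-time onto the initial manifold. We use it to transport winding numbers of short loops, which need not come from a cohomology class of the manifold. In dimension three there are enough of these winding numbers to reach every point in three rounds.

Section \ref{sec:def} contains the definitions. Section \ref{sec:cut} contains the cut-off construction and the uniqueness criterion, with the supporting lemmas gathered in Subsection \ref{sub:aux}. The remaining sections give the applications: torus bundles in Section \ref{sec:torus}, and three-manifolds in Section \ref{sec:three}.

\section{Basic definitions and conventions}\label{sec:def}

Let $M$ be a connected $n$-manifold without boundary. A \emph{complete flow} is a solution of the Ricci flow which is smooth on $M\times[0,T]$ and for which every $g(t)$ is complete. We write $d_t$ and $B_t$ for its distances and balls, $R$ for the scalar curvature, and
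\[
\Box=\partial_t-\Delta,\qquad \Box^*=-\partial_t-\Delta+R.
\]
The norm $|\Rm|$ dominates the sectional curvatures. Constants $C,C_n,c_n$ depend only on $n$ unless otherwise stated.

If $g_0$ is complete and $|\Rm|\leq\kappa$, Shi's solution exists on a maximal interval $[0,T_*)$ and has bounded curvature on compact subintervals. It satisfies $|\nabla^k\Rm|\leq C_{n,k}\kappa t^{-k/2}$ for $t\leq c_n/\kappa<T_*$. We say that \emph{strong uniqueness holds for $g_0$} if every complete flow starting from $g_0$ agrees with it as long as both are defined.

\begin{definition}
A point $o\in M$ is \emph{regular up to time $s$} if $|\Rm|(y,t)\leq1/t$ whenever $0<t\leq s$ and $d_t(o,y)\leq\sqrt t$.
\end{definition}

By \cite[Theorem 3.1]{Chen}, a complete flow with $|\Rm|\leq1$ at $t=0$ and $|\Rm|\leq1/t$ for $t>0$ satisfies $|\Rm|\leq C_n$. Together with \cite{ChenZhu} this gives:
\begin{enumerate}
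\item[(U)] If $|\Rm_{g_0}|\leq1$ and every point is regular up to time $s$, then the flow is Shi's solution on $[0,s]$.
\end{enumerate}

The \emph{space-time ball} of radius $L\leq\infty$ about $o$ is
\[
P(o,L,s)=\{(y,t):0\leq t\leq s,\ d_t(o,y)<L\}.
\]
Let $\cP$ be a covering space of it. The time function, the field $\partial_t$ and the metrics lift to $\cP$. The time slices of $\cP$ are in general incomplete, and their topology may change with time. Fix a lift of $\{o\}\times[0,s]$. Let $r$ be the distance from it within each slice, and let $\cB_t(A)$ be the set $\{r<A\}$ in the slice at time $t$. The function $r$ is locally Lipschitz on $\{r<L\}$. For $A<L$ the set $\{r\leq A\}$ is compact, being the image of $\{(v,t):v\in T_oM,\ |v|_{g(t)}\leq A\}$ under the lifted exponential map.

For an open subset $D$ of a Riemannian manifold and $\tau>0$, put $b(\tau)=n+\frac n2\log(4\pi\tau)$ and
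\[
\mu(D,\tau)=\inf\Big\{\int\big(\tau(4|\nabla w|^2+Rw^2)-w^2\log w^2\big)-b(\tau):\ w\in C_c^\infty(D),\ \int w^2=1\Big\}.
\]

All loops are Lipschitz. Suppose that $M$ is complete with $|\Rm|\leq1$. A loop at $x$ of length at most $2$ lifts under $\exp_x$ to a path starting at $0$. We call the loop \emph{essential} if this lift is not closed. By homotopy lifting, this property is preserved by free homotopies through loops of length at most $2$. By straightening the lift, an inessential loop can be contracted without increasing its length. In the same way an essential loop can be deformed to a (nonconstant) geodesic loop at $x$.

\begin{definition}
An \emph{$\ell$-character} on a set $U\subset M$ is a real function $\alpha$ on the loops in $U$ of length at most $\ell$ such that
\begin{enumerate}[(i)]
\item $\alpha$ is invariant under free homotopies through such loops;
\item $\alpha(\sigma*\sigma')=\alpha(\sigma)+\alpha(\sigma')$ whenever the left side is defined.
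\end{enumerate}
It \emph{detects} $\sigma$ if $\alpha(\sigma)\neq0$.
\end{definition}

Every class in $H^1(U;\R)$ defines a character, but there are others. For instance, on a plane with a cusp the winding number about the cusp is an $\ell$-character for small $\ell$.

\section{On cut-offs and local coverings along a complete flow.}\label{sec:cut}

We first compare the local entropies of two slices of $\cP$ and deduce a pseudolocality statement. For flows of bounded curvature these results are due to Perelman \cite{Perelman}, Chau, Tam and Yu \cite{CTY}, and Wang \cite{WangA,WangB}. From Wang we take the use of a local minimizer as final datum. For complete flows they are due to Huang and Peng \cite{HP2}. Since $\cP$ is neither complete nor a product, we need the different localization given below. Theorem \ref{thm:criterion} then supplies the coverings to which it is applied.

\begin{theorem}\label{thm:entropy}
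Let $\cP$ be a covering of $P(o,L,s)$ in a complete flow, with $o$ regular up to time $s$. If $0<A\leq L/9$, $\tau_0>0$ and $C_n(s+\tau_0)\leq A^2$, then
\[
\mu(\cB_s(A),\tau_0)\geq\mu(\cB_0(4A),\tau_0+s)-C_n\frac{s+\tau_0}{A^2}.
\]
\end{theorem}

\begin{proof}
By scaling we may take $A=1$. Put $\tau=\tau_0+s-t\leq1$ and $K=\{r\leq8\}$. By Lemmas \ref{lem:rho} and \ref{lem:smooth} there are smooth functions $\rho_j$ near $K$ with
\[
|\rho_j-r|\leq\tfrac12,\qquad|\nabla\rho_j|\leq2,\qquad(\Box\rho_j)_-\to0\ \text{ in }L^1(K).
\]

\emph{The potential.} Let $\Phi$ be smooth and nondecreasing on $(-\infty,5)$, zero on $(-\infty,3]$ and equal to $192(5-x)^{-2}$ on $[4,5)$. On the last interval $4\Phi''=\Phi^2/8$. Let $\theta$ be smooth and concave, with $\theta(x)=x$ for $x\leq\frac12$ and $\theta(x)=1$ for $x\geq2$. For large $\Lambda$ put $\Phi_\Lambda=\Lambda\theta(\Phi/\Lambda)$, extended by $\Lambda$ to $[5,\infty)$. Where $\theta'(\Phi/\Lambda)\neq0$ we have $\Phi\leq2\Phi_\Lambda$. Hence $4\Phi_\Lambda''\leq\frac12\Phi_\Lambda^2+C$. Define $V=\Phi_\Lambda(\rho_j)$ on $K$ and $V=\Lambda$ elsewhere. Then
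\begin{equation}\label{eq:V}
-\Box V\leq\tfrac12V^2+C+e_j,\qquad e_j\geq0,\quad\|e_j\|_{L^1}\to0\ \text{ as }j\to\infty.
\end{equation}
We also use $h=\phi(\rho_j)^2$, extended by zero, where $\phi$ is nonincreasing, equal to $1$ on $(-\infty,2]$ and zero on $[3,\infty)$. Then $Vh=0$ and $\Box h\leq C+C(\Box\rho_j)_-$.

\emph{The solution.} Let $D\Subset\cB_s(1)$ be a smooth connected domain. It suffices to bound $\mu=\mu(D,\tau_0)$ from below. By \cite{Rothaus} there is a minimizer $w\in C^\infty(D)\cap C(\overline D)$, positive in $D$ and zero on $\partial D$, with $\int w^2=1$ and
\begin{equation}\label{eq:EL}
-4\tau_0\Delta w+\tau_0Rw-w\log w^2=(b(\tau_0)+\mu)w.
\end{equation}
Extend $w$ by zero and put $W=\theta_\varepsilon(w)$. Here $\theta_\varepsilon$ is smooth and convex, equal to $\varepsilon$ on $[0,\varepsilon/2]$ and to the identity on $[2\varepsilon,\infty)$. We solve
\[
\Box^*u+Vu=0
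\]
backwards from time $s$, with $u=W^2$ near $K$ at that time, as follows.

By compactness, $[0,s]$ can be divided into finitely many intervals, over each of which $K$ lies in a relatively compact product region with smooth connected cross-section. Solve the Dirichlet problems on these regions in turn. At the start of each step, multiply the datum by a cut-off which is $1$ near $K$ and is supported in the cross-sections involved.

The function $u$ is smooth and positive near $K$. By the maximum principle $u\leq C'$. Here and below $C'$ may depend on the flow, $D$ and $\tau_0$, but not on $j,\varepsilon,\Lambda$. For smooth $\psi\geq0$, integration by parts gives
\begin{equation}\label{eq:dual}
\int\psi u\,\Big|_t\leq\int\psi u\,\Big|_s-\int_t^s\!\!\int(\Box\psi+V\psi)u,
\end{equation}
with equality if $\psi$ is supported in $K$.

We write $o(1)$ for terms which vanish when we let $j\to\infty$, then $\varepsilon\to0$, then $\Lambda\to\infty$. Taking $\psi=1$, $\psi=V$ and $\psi=h$ in \eqref{eq:dual}, and using \eqref{eq:V}, we obtain
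\begin{equation}\label{eq:mass}
\int u\,\Big|_t\leq1+o(1),\qquad\iint V^2u\leq Cs+o(1),\qquad m:=\int hu\,\Big|_0\geq1-Cs-o(1).
\end{equation}

\emph{The Harnack quantity.} Write $u=(4\pi\tau)^{-n/2}e^{-f}$ and set
\begin{align*}
v&=\big[\tau(2\Delta f-|\nabla f|^2+R+V)+f-n-\mu\big]u\\
&=-4\tau\sqrt u\,\Delta\sqrt u+\tau(R+V)u-u\log u-(b(\tau)+\mu)u.
\end{align*}
We claim that
\begin{equation}\label{eq:harnack}
(\Box^*+V)v=-2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u+(2V-\tau\Box V)u.
\end{equation}
Indeed, $(\Box^*+V)(\psi u)=u\,\mathcal L\psi$, where $\mathcal L=\partial_\tau-\Delta+2\langle\nabla f,\nabla\cdot\rangle$. For $V=0$, \eqref{eq:harnack} is the pointwise identity of \cite[Proposition 9.1]{Perelman}. The potential adds $V$ to $\partial_\tau f$, and this contributes $\tau(2\Delta V-2\langle\nabla f,\nabla V\rangle)+V$. The term $\tau V$ in the bracket contributes $V+\tau(\partial_\tau V-\Delta V+2\langle\nabla f,\nabla V\rangle)$. The sum is $2V-\tau\Box V$, as claimed.

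At time $s$, \eqref{eq:EL} gives $v=0$ where $w>2\varepsilon$. At the other points of $K$ we have $W\leq2\varepsilon$ and, by convexity, $\Delta W\geq-C'$. Thus $v_+=o(1)$ on $K$ at time $s$.

Fix a smooth $\xi:\cP\to[0,1]$, equal to $1$ near $\{r\leq6\}$ and supported in $\{r<7\}$. Near the support of $d\xi$ we have $V=\Lambda$, and $u$ is constant there at time $s$. Local parabolic estimates at scale $\Lambda^{-1/2}$ give $|\nabla^2u|\leq C'\Lambda$ there. Since $u\geq0$, Taylor's formula then gives $|\nabla u|^2\leq C'\Lambda u$. So on the support of $d\xi$,
\[
|v|\leq C'\Lambda,\qquad-\Box\xi^6-V\xi^6\leq C'\xi^4-\Lambda\xi^6\leq C'\Lambda^{-2}.
\]
By \eqref{eq:harnack} and Kato's inequality, $(\Box^*+V)v_+\leq(2V-\tau\Box V)_+u$. Testing with $\xi^6$ and using \eqref{eq:V} and \eqref{eq:mass}, we find
\begin{equation}\label{eq:vplus}
\int hv\,\Big|_0\leq\int\xi^6v_+\,\Big|_0\leq o(1)+\frac{C'}\Lambda+C\iint(1+V^2)u\leq Cs+o(1).
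\end{equation}

\emph{Conclusion.} At time $0$ use $\sqrt{hu/m}$ as a test function for $\mu_0=\mu(\cB_0(4),\tau_0+s)$. An integration by parts gives
\[
\int hv\geq m(\mu_0-\mu)-m\log m+\int uh\log h-4\tau\int|\nabla\phi(\rho_j)|^2u.
\]
Since $h\log h\geq h-1$, \eqref{eq:mass} and \eqref{eq:vplus} yield $m(\mu_0-\mu)\leq C(s+\tau_0)+o(1)$. As $m\geq\frac12$, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:pseudo}
For $\lambda\in(0,1]$ there is $\varepsilon(n,\lambda)>0$ with the following property. Consider a complete flow with $|\Rm_{g_0}|\leq1$, and let $s\leq\varepsilon(n,\lambda)$. If no geodesic loop of $g_0$ at $o$ of length at most $\lambda$ is contractible in $P(o,\lambda,s)$, then $o$ is regular up to time $s$.
\end{corollary}

\begin{proof}
We follow the scheme of \cite[\S10]{Perelman} and \cite{WangB}. Suppose that there are counterexamples with $s_i\to0$. Let $t_i\in(0,s_i)$ be the largest time up to which $o_i$ is regular. Then $|\Rm|=1/t_i$ at some point of the closed ball of radius $\sqrt{t_i}$ at time $t_i$. Pass to the universal cover $\cP_i$ of $P(o_i,\lambda,t_i)$. In its initial slice the injectivity radius at the centre is at least $\lambda/2$, by Klingenberg's lemma.

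Rescale so that $t_i=1$. On initial balls of any fixed radius, the metrics tend uniformly to the Euclidean one in normal coordinates, and $R\to0$. The isoperimetric constants therefore tend to the Euclidean one. By symmetrization and the Euclidean logarithmic Sobolev inequality, $\mu(\cB_0(4A),\tau)\geq-o(1)$ for fixed $A$, uniformly for bounded $\tau$. Theorem \ref{thm:entropy} now gives $A_i\to\infty$ such that
\begin{equation}\label{eq:mu}
\mu(\cB_t(10A_i),\tau)\geq-o(1)\quad\text{uniformly for }0<t\leq1,\ 0<\tau\leq A_i.
\end{equation}

Start from a point $(y,t)$ with $t=1$, $r\leq1$ and $Q:=|\Rm|(y,t)=1$. Replace it by $(z,t')$ whenever
\[
t'\leq t,\quad|\Rm|(z,t')\geq1/t',\quad|\Rm|(z,t')>4Q,\quad r(z,t')\leq r(y,t)+A_iQ^{-1/2}.
\]
The points so obtained stay in the compact set $\{r\leq1+2A_i\}$, so the process stops. At the final point $Qt\geq1$. Hence $|\Rm|\leq4Q$ on $\{r\leq r(y,t)+A_iQ^{-1/2}\}$ during the interval $[t-\frac1{2Q},t]$. On the smaller set defined with $A_i-1$ in place of $A_i$, \cite[Lemma 8.3(b)]{Perelman} gives $\partial_tr\geq-C\sqrt Q$. So the backward worldlines from the ball of radius $\frac12A_iQ^{-1/2}$ about $(y,t)$ remain in this set throughout the interval.

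Rescale by $Q$. The bound \eqref{eq:mu} gives noncollapsing \cite[\S4]{Perelman}. By \cite{Hamilton}, a subsequence converges to a complete flow of bounded curvature. Its final slice is not flat, and by \eqref{eq:mu} it satisfies $\mu(\cdot,\tau)\geq0$ for all $\tau>0$. But the only complete manifold of bounded curvature with this last property is Euclidean space; see \cite{WangA,WangB}. This is a contradiction.
\end{proof}

The next theorem is the uniqueness mechanism. The characters may be undefined on a set already known to be regular, and the time $\varepsilon$ does not depend on that set. The theorem can therefore be applied repeatedly. Lengths refer to $g_0$.

\begin{theorem}\label{thm:criterion}
For $\ell\in(0,1]$ there is $\varepsilon=\varepsilon(n,\ell)>0$ with the following property. Consider a complete flow on $[0,T]$ with $T\leq\varepsilon$ and $|\Rm_{g_0}|\leq1$. Let $Y\subset M$ be a possibly empty set such that every point with $d_0(\cdot,Y)<1$ is regular up to time $T$. If each geodesic loop at $o$ of length at most $\ell$ is detected by some $\ell$-character on $M\setminus Y$, then $o$ is regular up to time $T$.
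\end{theorem}

\begin{proof}
We may assume $d_0(o,Y)\geq1$. Put $\lambda=\ell/32$, and let $c$ and $\delta=C_n\sqrt T$ be as in Lemma \ref{lem:centre}. Choose $\varepsilon$ so that $3\delta\leq\lambda$ and Corollary \ref{cor:pseudo} applies.

\emph{Claim. If $d_0(c(o,t),o)\leq\lambda$ for all $t\leq s$, then $o$ is regular up to time $s$.}

The claim implies the theorem. Indeed, let $s_*$ be the supremum of the times $s$ satisfying its hypothesis. It is positive by Lemma \ref{lem:centre}(ii). By the claim and Lemma \ref{lem:centre}(iii), $d_0(c(o,t),o)\leq\delta$ for $t<s_*$. By (ii) again, this distance is at most $2\delta$ for all $t$ near $s_*$. So the hypothesis holds with $s=T$.

To prove the claim, put $P=P(o,\lambda,s)$. By Lemma \ref{lem:centre}(i),
\begin{equation}\label{eq:cP}
c(P)\subset B_0(o,\ell/8).
\end{equation}
Moreover,
\begin{equation}\label{eq:avoid}
d_0(c(y,t'),z)>\tfrac18\qquad\text{if }(y,t)\in P,\ t'\leq t,\ z\in Y.
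\end{equation}
Otherwise Lemma \ref{lem:centre}(iv) gives $d_0(y,z)\leq\frac12$, so that $y$ is regular. Then $d_0(y,c(y,t))\leq\delta$, and \eqref{eq:cP} gives $d_0(o,z)<1$, a contradiction.

Suppose that a geodesic loop $\gamma$ at $o$ of length at most $\lambda$ bounds a Lipschitz disc $(F_1,F_2):D^2\to P\subset M\times[0,s]$. We show that $\alpha(\gamma)=0$ for every $\ell$-character $\alpha$ on $M\setminus Y$. This contradicts the hypothesis, and the claim then follows from Corollary \ref{cor:pseudo}.

We use the following observation. Let four points be joined in pairs by paths $p_{ij}$ in $M\setminus Y$ of length at most $\ell/8$, where $p_{ji}$ is the reverse of $p_{ij}$. Put $e(ijk)=\alpha(p_{ij}p_{jk}p_{ki})$. Then $e$ is alternating and
\begin{equation}\label{eq:cocycle}
e(012)+e(023)=\alpha(p_{01}p_{12}p_{23}p_{30})=e(123)+e(013),
\end{equation}
because the loops needed to verify this consist of at most eight paths.

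Map the three-ball $D^2\times[0,1]$ to $M\times[0,s]$ by
\[
\Theta(z,\zeta)=(F_1(z),\zeta F_2(z)).
\]
Its boundary consists of the top disc $D^+=D^2\times\{1\}$ and a complementary disc $D^-$, which is mapped into $M\times\{0\}$. Triangulate the ball so that $D^\pm$ are subcomplexes and the base point of $\gamma$ is a vertex. By Lemma \ref{lem:centre}(ii), we can take the triangulation so fine that $c\circ\Theta$ maps each simplex to a set of diameter at most $\delta$, and each edge of $D^-$ has an image of length at most $\delta$.

To an edge of $D^-$ assign its image under $\Theta$. To any other edge assign a minimizing $g_0$-geodesic between the images of its endpoints under $c\circ\Theta$. These assignments agree at the vertices, since $c(x,0)=x$. By \eqref{eq:avoid} the paths miss $Y$. By \eqref{eq:cocycle} they define a simplicial $2$-cocycle $e$ on the ball. It vanishes on the triangles of $D^-$, whose boundaries are contracted through short loops by $\Theta$. Hence $e(D^+)=0$.

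Now join $o$ to $c\circ\Theta$ of each vertex of $D^+$ by a path of length at most $\ell/8$, which is possible by \eqref{eq:cP}. For boundary vertices use initial arcs of $\gamma$. Apply \eqref{eq:cocycle} to the cone from $o$ over each triangle of $D^+$, and add. The contributions of interior edges cancel. Each boundary edge contributes zero, except the last one, which contributes $\alpha(\gamma)$. Thus $\alpha(\gamma)=e(D^+)=0$.
\end{proof}

\begin{corollary}\label{cor:alldim}
Let $g_0$ be complete with bounded curvature. Suppose that for some $\ell>0$ every geodesic loop of length at most $\ell$ is detected by an $\ell$-character on $M$. Then strong uniqueness holds for $g_0$.
\end{corollary}

\begin{proof}
After scaling, Theorem \ref{thm:criterion} with $Y=\emptyset$ and (U) show that any complete flow is Shi's solution for a short time. Each metric of Shi's solution has bounded curvature and is bi-Lipschitz to $g_0$. Its sufficiently short geodesic loops are therefore essential for $g_0$, so it satisfies the hypothesis with a smaller $\ell$. Hence the set of times up to which the two flows agree is open as well as closed.
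\end{proof}

\subsection{Auxiliary results.}\label{sub:aux}

We begin with the exhaustion function used to define the potential.

\begin{lemma}\label{lem:rho}
Let $\cP$ cover $P(o,L,s)$. On $\{r<L\}$ there is a locally Lipschitz function $\rho$ with
\[
r\leq\rho\leq r+C_0,\qquad|\nabla\rho|\leq1,\qquad\Box\rho\geq0\ \text{ weakly},
\]
where $C_0$ depends on the flow and on $o$. If $o$ is regular up to time $s$, one can take $C_0=C_n\sqrt s$.
\end{lemma}

\begin{proof}
Let $a(t)>0$ be smooth and nondecreasing, with $|\Rm|\leq a^{-2}$ on $\{r\leq a\}$. A small constant always has this property. If $o$ is regular, so does $a=\frac12\sqrt{t+\sigma}$ for all small $\sigma>0$. By \cite[Lemma 8.3(a)]{Perelman}, $\Box r\geq-C/a$ on $\{r>a\}$ off the cut locus. This also holds weakly, because the singular part of $\Delta r$ is nonpositive.

Let $\varphi$ be smooth and convex, equal to $2$ on $[0,\frac32]$ and to the identity on $[3,\infty)$. Since $\varphi(x)-x\varphi'(x)\geq0$, we get $\Box(a\varphi(r/a))\geq-C/a$. Take $\rho=a\varphi(r/a)+C\int_0^ta^{-1}$.
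\end{proof}

\begin{lemma}\label{lem:smooth}
Near a compact set $K\subset\{r<L\}$ there are smooth functions $\rho_j$ converging uniformly to $\rho$, with $|\nabla\rho_j|\leq2$ and $(\Box\rho_j)_-\to0$ in $L^1(K)$.
\end{lemma}

\begin{proof}
Take a finite partition of unity $\chi_k$ subordinate to product charts, and let $J_k$ be spatial mollification in the $k$-th chart. Then
\[
\Box\sum_k\chi_kJ_k\rho=\sum_k\chi_kJ_k\Box\rho+\sum_k\chi_k[\Box,J_k]\rho+\sum_k\big(\Box\chi_k\,J_k\rho-2\langle\nabla\chi_k,\nabla J_k\rho\rangle\big).
\]
The first sum is nonnegative. As the mollification parameter tends to zero, the second tends to zero in $L^1$ by Friedrichs' commutator lemma. So does the third, because $\sum\chi_k=1$. The gradient of $\sum\chi_kJ_k\rho$ is at most $1+o(1)$. This function and all its spatial derivatives are Lipschitz in time, so a further mollification in time preserves these properties.
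\end{proof}

The last lemma constructs the coarse retraction. It uses Bamler's $H_n$-centres \cite{Bamler}, and we check that they require no curvature bound.

\begin{lemma}\label{lem:centre}
For a complete flow on $[0,T]$ and $\delta=C_n\sqrt T$, there is a map $c:M\times[0,T]\to M$, not necessarily continuous, such that $c(x,0)=x$ and:
\begin{enumerate}[(i)]
\item $d_0(c(x,t),c(y,t))\leq d_t(x,y)+\delta$;
\item each point of $M\times[0,T]$ has a neighbourhood whose image has $d_0$-diameter at most $\delta$;
\item if $x$ is regular up to time $t$, then $d_0(c(x,t),x)\leq\delta$;
\item if $\delta\leq\frac18$, all points of $B_0(z,1)$ are regular up to time $T$, and $d_0(c(y,t),z)\leq\frac18$, then $d_0(y,z)\leq\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega\Subset M$ be a smooth domain. Let $\nu^\Omega_{x,t}$ be the measures for which $\int f\,d\nu^\Omega_{x,t}$ solves the Dirichlet problem for $\Box$ with initial datum $f$. Let $\nu_{x,t}$ be their increasing limit as $\Omega$ exhausts $M$. Lemma \ref{lem:rho}, for the trivial covering and $L=\infty$, gives a proper supersolution $\rho$. By the maximum principle,
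\[
1-\nu^\Omega_{x,t}(\Omega)\leq\rho(x,t)\Big/\min_{\partial\Omega\times[0,T]}\rho .
\]
So $\nu_{x,t}$ is a probability measure. Comparison with the function $\rho$ centred at $x$ also gives, for a suitable $C_n$,
\begin{equation}\label{eq:first}
\int d_0(x,\cdot)\,d\nu_{x,t}\leq\delta/2\qquad\text{if $x$ is regular up to time }t.
\end{equation}

Put $H=(n-1)\pi^2/2+4$. We have $(\partial_t-\Delta_x-\Delta_y)d_t^2(x,y)\geq-H$ in the barrier sense \cite[\S3]{Bamler}. This is a computation along one minimizing geodesic: apply the second variation formula to parallel normal fields multiplied by $\cos(\pi\sigma/2d_t)$ and by $\sin(\pi\sigma/2d_t)$, where $\sigma$ is arc length. The maximum principle on $\Omega\times\Omega$ gives
\begin{equation}\label{eq:var}
\iint d_0^2\,d\nu_{x,t}\,d\nu_{y,t}\leq d_t^2(x,y)+Ht.
\end{equation}
Taking $y=x$, we can choose $c(x,t)$ with $\int d_0^2(c(x,t),\cdot)\,d\nu_{x,t}\leq Ht$. Assume $\delta\geq8\sqrt{HT}$. Then \eqref{eq:var}, \eqref{eq:first} and the triangle inequality give (i) and (iii).

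By Chebyshev's inequality, $B_0(c(x,t),\delta/4)$ has $\nu_{x,t}$-measure at least $\frac34$. The $\nu_{x',t'}$-measure of a fixed open set is lower semicontinuous in $(x',t')$. So for $(x',t')$ near $(x,t)$, this ball meets $B_0(c(x',t'),\delta/4)$. This proves (ii).

For (iv), let $f:M\to[0,1]$ be continuous, equal to $1$ on $B_0(z,\frac14)$ and supported in $B_0(z,\frac13)$. Put $w(x,t)=\int f\,d\nu_{x,t}$. By \eqref{eq:first}, $w\leq3\delta\leq\frac38$ on the sphere $d_0(\cdot,z)=\frac12$ at all times. The maximum principle, applied to the Dirichlet approximations, gives the same bound outside this sphere. On the other hand $w(y,t)\geq\frac34$.
\end{proof}

\section{Applications. Collapsing torus bundles in arbitrary dimension.}\label{sec:torus}

As a first illustration we consider a class in which the characters are evident. No symmetry is assumed at positive times.

\begin{theorem}
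Let $p:M\to B$ be a principal $T^k$-bundle and $g_0$ a complete invariant metric of bounded curvature. If the quotient metric on $B$ has bounded curvature and injectivity radius at least $\iota>0$, then strong uniqueness holds for $g_0$.
\end{theorem}

\begin{proof}
In this proof constants depend also on $\iota$ and the curvature bounds. A short loop at $x$ lies over the ball $B(p(x),\iota)$, and so has a class in $H_1(T^k;\R)$. This class is additive and invariant under homotopies through short loops. Its components are therefore characters. By Corollary \ref{cor:alldim}, it remains to show that sufficiently short geodesic loops have nonzero class. Equivalently, we must bound from below the injectivity radius, at a lift of $x$, of the covering $\R^k\times B(p(x),\iota)$.

Along a horizontal geodesic, let $S$ be the shape operator of the fibres in its direction. Then $H=\operatorname{tr}S$ is the logarithmic derivative of the volume of the fibres. By O'Neill's formula the integrability tensor of the submersion is bounded. The Riccati equation then gives $H'\leq-H^2/k+C$. Since $H$ is defined on all of $\R$, this forces $|H|\leq C$.

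The fibres of the covering are Euclidean spaces. Transport a ball of radius $\iota/4$ in the central fibre along horizontal radial geodesics of length at most $\iota/4$. It sweeps out a volume at least $C^{-1}$ inside the ball of radius $\iota/2$. The injectivity radius bound now follows from \cite{CGT}.
\end{proof}

An example is $\R\times S^{2m+1}$, $m\geq1$, with the Hopf fibres over $s\in\R$ scaled by $1/\cosh s$. This manifold and its ends are simply connected, and its injectivity radius tends to zero at infinity.

\section{Applications. Strong uniqueness on three-manifolds.}\label{sec:three}

This section proves the main result.

\begin{theorem}\label{thm:main}
Let $(M^3,g_0)$ be complete with bounded curvature. Then every complete Ricci flow starting from $g_0$ coincides with Shi's solution as long as both are defined.
\end{theorem}

In Subsection \ref{sub:dec} we derive the theorem from a decomposition of $M$ along tori. The decomposition is modelled on the graph structure of collapsed three-manifolds \cite{CG}. We need it in a form which accounts for all loops below a fixed length, and we prove this in Subsection \ref{sub:lim} with Fukaya's limit groups \cite{Fukaya}.

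\subsection{A decomposition along tori and the proof of uniqueness.}\label{sub:dec}

Call a complete, noncompact, simply connected three-manifold $M$ \emph{$\eta$-flat} if $|\nabla^k\Rm|\leq\eta$ for $0\leq k\leq1/\eta$. Every closed connected surface embedded in $M$ separates it, and so is two-sided and orientable.

A \emph{neck} is an embedded torus $S$ of diameter at most $1$ in $M$ with two properties. First, its normal exponential map is a diffeomorphism from $S\times(-100,100)$ onto $N(S)=\{d(\cdot,S)<100\}$. Second, every essential loop in $N(S)$ of length at most $1$ is nonzero in $H_1(N(S);\R)$. The \emph{collar} of $S$ is $\{d(\cdot,S)<1\}$. Given $\ell$, let $E(S)$ be the space of $\ell$-characters on the collar which are induced by $H^1(N(S);\R)$.

Fix a maximal family of necks with mutual distances at least $10$. It cuts $M$ into closed connected \emph{pieces}. Since every neck separates, the adjacency graph of the pieces is a tree. For a piece $X$, let $X^+$ be the union of $X$ and the collars of its boundary necks.

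\begin{proposition}\label{prop:dec}
There are universal constants $\eta,\ell\in(0,\frac12)$ such that, if $M$ is $\eta$-flat, every piece $X$ is of one of the following types.
\begin{enumerate}[(a)]
\item \emph{Tube:} $\partial X$ consists of two necks $S,S'$, and $X^+\subset N(S)\cap N(S')$.
\item \emph{Cap:} $X$ is compact, $\partial X$ is one neck, and $X^+$ lies in an open solid torus $U$ in which every essential loop of length at most $1$ is homologically nontrivial.
\item \emph{Rank one piece:} there is an $\ell$-character $\beta$ on $X^+$ which detects every essential loop of length at most $\ell$, and whose restriction spans $E(S)$ for each neck $S\subset\partial X$.
\end{enumerate}
\end{proposition}

In (c) it is allowed that $\beta=0$ or $E(S)=0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The argument can be restarted at any time before $T_*$, so it suffices to prove agreement for a short time. Lifting to the universal cover, we may assume that $M$ is simply connected. If $M$ is compact, the flow has bounded curvature and we are done. So assume that $M$ is noncompact.

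Scale so that $\sup|\Rm_{g_0}|$ is very small. Then Shi's solution at time $1$ is an $\eta$-flat metric $\bar g$, and lengths for $\bar g$ and $g_0$ differ by a factor at most $2$. We decompose $(M,\bar g)$. An $\ell$-character for $\bar g$ is an $\ell/2$-character for $g_0$. A geodesic loop of $g_0$ of length at most $\ell/2$ is essential for $\bar g$, since otherwise it could be contracted through loops of $g_0$-length at most $2\ell$. Assume $T\leq\varepsilon(3,\ell/2)$, as in Theorem \ref{thm:criterion}. By (U), it is enough to show that every point is regular up to time $T$.

To each piece attach a space $E(X)$ of $\ell$-characters on $X^+$. For a tube it is induced by $H^1(X^+;\R)$, for a cap it is induced by $H^1(U;\R)=\R$, and for a rank one piece it is $\R\beta$. These spaces have three properties.
\begin{itemize}
\item Each essential loop of length at most $\ell$ based in $X$ is detected by an element of $E(X)$.
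\item Restriction maps $E(X)$ to $E(S)$ for each neck $S\subset\partial X$, and is onto unless $X$ is a cap.
\item Elements of the spaces $E(X)$ which agree on common collars glue to an $\ell$-character. Indeed, each loop of length at most $\ell$ lies in one of the open sets $X^+$, and these overlap only in collars.
\end{itemize}
Because the pieces form a tree, an element of one $E(X)$ can be extended piece by piece, and only caps can obstruct the extension.

The \emph{core} of a cap $X$ with boundary $S$ is $\{y\in X:d(y,S)\geq3\}$. If the core is deleted, the rest of $X^+$ lies in $N(S)$. Every element of $E(S)$ then extends over it, and the obstruction disappears. The $1$-neighbourhood of the core for $g_0$ lies in $X$. So once all points of a cap are known to be regular, its core may be put into the set $Y$ of Theorem \ref{thm:criterion}.

For a cap $X$, let $\widehat X$ be the union of $X$ and the maximal chain of tubes attached to it. Extend a generator of $E(X)$ along this chain to a character $\alpha_X$. Since $M$ is noncompact, the chain cannot end at another cap. So either $\widehat X=M$, or $\widehat X$ is bounded by one neck $S_X$ of a rank one piece. In the latter case $\dim E(S_X)\leq1$.

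\emph{First round.} Suppose that $\widehat X=M$ or that $\alpha_X$ restricts to zero in $E(S_X)$. Then $\alpha_X$ extends by zero to $M$. By Theorem \ref{thm:criterion} with $Y=\emptyset$, all points of $X$ are regular.

\emph{Second round.} Let $Y$ be the union of the cores of the caps just treated. For every remaining cap $X$, the restriction of $\alpha_X$ spans $E(S_X)$. An extension arriving at $S_X$ from outside can therefore be continued over $\widehat X$ by a multiple of $\alpha_X$. Consequently the character $\alpha_X$ of each remaining cap extends to $M\setminus Y$. By Theorem \ref{thm:criterion}, all points of all caps are regular.

\emph{Third round.} Let $Y$ be the union of all cores. For any piece $X$ which is not a cap, every element of $E(X)$ now extends to $M\setminus Y$. By Theorem \ref{thm:criterion}, all remaining points are regular.
\end{proof}

\subsection{Limit groups and the proof of the decomposition.}\label{sub:lim}

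We recall the construction of \cite[\S\S3--4]{Fukaya}. Let $M_i$ be $\eta_i$-flat with $\eta_i\to0$, and let $x_i\in M_i$. Pull back the metric by $\exp_{x_i}$ to the ball of radius $\eta_i^{-1/4}$ in $T_{x_i}M_i=\R^3$. These metrics converge smoothly on compact sets to the Euclidean metric.

The local isometries $\gamma$ with $\exp_{x_i}\circ\gamma=\exp_{x_i}$ form the fundamental pseudogroup $\Gamma_i$. On bounded sets its orbits are the fibres of $\exp_{x_i}$. Its elements preserve orientation, and the nontrivial ones have no fixed points. A loop at $x_i$ of length at most $2$ determines an element of $\Gamma_i$, which is nontrivial exactly when the loop is essential. A path of bounded length identifies the pseudogroups at its endpoints.

Along a subsequence, $\Gamma_i$ converges to a closed group $G$ of isometries of $\R^3$, which we call a \emph{limit group}. This means that bounded sequences in $\Gamma_i$ subconverge smoothly to elements of $G$, and that every element of $G$ is such a limit. The identity component $G_0$ is nilpotent, and $(M_i,x_i)$ converges to $\R^3/G$ in the pointed Gromov--Hausdorff sense.

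Since $\R^3/G$ is noncompact, there are only three possibilities. Either $\dim G\leq1$, or $G_0$ is the group of translations of a plane, or $G_0$ is the group $\R\times SO(2)$ of screw motions about an axis. We also use the following fact.
\begin{enumerate}
\item[(F)] For large $i$, the orbit of a point under the powers of a nontrivial $\gamma\in\Gamma_i$ cannot stay in a fixed ball.
\end{enumerate}
Indeed, such an orbit would be finite, and $\gamma$ would fix its circumcentre.

\begin{lemma}\label{lem:soul}
Suppose that $\dim G=2$, and fix $L$. For large $i$ there is an embedded torus or circle $\Sigma_i$, at bounded distance from $x_i$, whose normal exponential map is a diffeomorphism onto its $L$-neighbourhood $U_i$. Every essential loop in $U_i$ of length at most $1$ is nonzero in $H_1(U_i;\R)$. If $F_i$ is the distance from $\Sigma_i$, signed in the case of a torus, then $|F_i(y)-F_i(z)|=d(y,z)+o(1)$ on $U_i$.
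\end{lemma}

\begin{proof}
If $G_0$ is planar, then $G$ acts on the line $\R^3/G_0$ trivially or through one reflection. So in suitable Euclidean coordinates, the orbits of $G$ are the level sets of one of the functions
\[
q=z_3,\qquad q=z_3^2,\qquad q=z_1^2+z_2^2.
\]
On a large ball about $x_i$, let $h_i(y)$ be the value of $q$ at a measurably chosen shortest lift of $y$. Put
\[
q_i(y)=\int_{T_yM_i}h_i(\exp_yv)\,\varphi(|v|)\,dv,
\]
where $\varphi$ is a fixed mollifier. The lifts of $h_i$ converge locally uniformly to $q$. Hence the lifts of $q_i$ converge smoothly to $q$ plus a constant.

In the first case let $\Sigma_i$ be the level set of $q_i$ through $x_i$. In the other two cases let $\Sigma_i$ be the set where $\nabla q_i$ is orthogonal to the eigenspaces of $\nabla^2q_i$ with eigenvalues near $2$. By the implicit function theorem, the full preimage $\widetilde\Sigma_i$ is a single sheet, which converges smoothly to a plane or to the axis. As $G$ is transitive on this limit, $\Sigma_i$ is compact and connected, and its intrinsic diameter tends to zero. The assertions about the normal exponential map and $F_i$ follow by lifting geodesics and from the convergence to $\R^3/G$.

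If $q=z_3^2$, some element of $\Gamma_i$ exchanges the sides of $\widetilde\Sigma_i$. Then $\Sigma_i$ is one-sided, which is impossible.

Nearest point projection to $\widetilde\Sigma_i$ commutes with $\Gamma_i$, which acts freely. So an essential loop of length at most $1$ projects to a loop in $\Sigma_i$ of length at most $2$ whose lift to $\widetilde\Sigma_i$ is not closed. If $\Sigma_i$ is a circle, such a loop has nonzero degree, and we are done.

If $\Sigma_i$ is a surface, its Gauss curvature and its area tend to zero. By the Gauss--Bonnet theorem it is a torus. The projected loop is homotopic to a geodesic loop of $\Sigma_i$ of length at most $2$. Suppose that it is contractible. Then the universal cover of $\Sigma_i$ contains a simple geodesic loop of length at most $2$. This loop bounds a disc $D$ of total curvature at least $\pi$, so the area of $D$ tends to infinity. By Bishop's inequality, $D$ contains a point at distance greater than $5$ from $\partial D$. A deck transformation moves a point of $\partial D$ to within distance $1$ of that point. It therefore maps $D$ onto a proper subdisc of the same area, which is absurd.
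\end{proof}

\begin{lemma}\label{lem:pieces}
Let $X_i$ be pieces of $M_i$ at bounded distance from $x_i$. If $\dim G=2$, then $X_i$ is a tube or a cap for large $i$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:soul} with $L$ exceeding $d(X_i,\Sigma_i)$ by at least $1000$, and work in $\{|F_i|<L-200\}$. Every level set of $F_i$ there is a neck, provided that, when $\Sigma_i$ is a circle, its level is at least $101$.

Let $S$ be a neck of the chosen family in this region, and let $s$ be a value of $F_i$ on $S$. The sets $\{F_i>s+2\}$ and $\{F_i<s-2\}$ are connected and miss $S$. Each side of $S$ contains a point at distance $95$ from $S$, and there $|F_i-s|\geq94$. So the two sets lie on opposite sides of $S$, and $s\geq94$ in the case of a circle.

The necks of the family are therefore ordered by their values $s$. By maximality, consecutive values differ by at most $25$, and in the case of a circle the first value is at most $115$. A piece between two consecutive necks is a tube. The piece inside the first neck is a cap.
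\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Suppose not. Then there are $\eta_i,\ell_i\to0$ and pieces $X_i\subset M_i$ of none of the three types. By Lemma \ref{lem:pieces}, all limit groups based at bounded distance from $X_i$ have dimension at most one. We show that $X_i$ satisfies (c) for large $i$.

Let $O_i$ be the set of points at distance less than $6$ from an essential loop in $X_i^+$ of length at most $\ell_i$. If $O_i$ is empty, $\beta=0$ will do. The assertions below are proved along a subsequence of an arbitrary sequence $x_i\in O_i$. They therefore hold at all points of $O_i$ once $i$ is large. We omit the index $i$ on elements of $\Gamma_i$.

\emph{Step 1: stabilizers.} Suppose that nontrivial elements $\gamma$ move a point $p$ by $o(1)$. By (F), the points $\gamma^kp$ leave every fixed ball, in steps of size $o(1)$. So the orbit $Gp$ is not discrete. The same argument applies to convergent sequences of points $p$.

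It follows that $\dim G=1$. It also follows that $G_0$ is not a circle of rotations, for a point of its axis would have a discrete orbit. Thus $G_0$ is generated by a Killing field $Z$ without zeros, and all stabilizers are finite. Their orders at points of $B(0,10)$ are bounded uniformly over all the limit groups in question. Otherwise a diagonal argument would produce a limit group containing a circle of rotations. Let $m$ be a common multiple of these orders.

\emph{Step 2: elements near the identity.} Put $\|\gamma\|=\sup_{|z|\leq1}|\gamma z-z|$, and normalize $Z$ so that $\sup_{|z|\leq1}|Z|=1$. Let $a\in\Gamma_i$ be a nontrivial element of least norm. Then $a\to\id$, since $G$ is not discrete.

An isometry is determined smoothly by its values at $0$ and at the unit coordinate points. Hence, if $b\neq\id$ and $b\to\id$, the maps $(b-\id)/\|b\|$ subconverge smoothly to a vector field of norm one. Powers of $b$ converge to the flow of this field, so the field is $\pm Z$. For one choice of sign we thus have
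\[
a^{\mp1}b-\id=\Big(1-\frac{\|a\|}{\|b\|}\Big)(b-\id)+o(\|a\|),\qquad\text{so}\qquad\|a^{\mp1}b\|\leq\|b\|-\tfrac12\|a\|.
\]
Iterating, we obtain
\begin{equation}\label{eq:cyclic}
b=a^k\quad\text{with }|k|\,\|a\|\leq2\|b\|.
\end{equation}
By (F), the powers $a^k$ with $|k|\,\|a\|\leq1$ are distinct. So \eqref{eq:cyclic} characterizes the pair $a^{\pm1}$, and this pair is preserved under a bounded change of base point. It defines a geodesic loop $a_x$ at each $x\in O_i$, up to orientation, which depends continuously on $x$.

\emph{Step 3: orientation.} Let $O_i'\subset O_i$ be defined with $5$ in place of $6$. We claim that the loops $a_x$ can be oriented continuously on $O_i'$.

Rescale by $1/|a(0)|$. Since $Z(0)\neq0$, the map $a$ converges smoothly to a unit translation. So the quotient by $a$ of a neighbourhood of $0$, which maps to $M_i$ by a local isometry, converges smoothly to the flat product $(\R/\Z)\times\R^2$.

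A closed curve near one of the circle factors has small normal holonomy. A parallel normal frame along it therefore becomes periodic when turned at a small constant rate. Call the curve \emph{balanced} if its curvature vector has constant components in this frame. Write the curve as the graph of $y\in C^{2,1/2}(\R/\Z;\R^2)$. The condition says that these components vanish modulo constants. For the flat metric, its linearization at a constant is $y\mapsto y''$. This operator is onto $C^{0,1/2}$ modulo constants, and its kernel consists of the constants. By the implicit function theorem, the balanced curves near the circle factors form a two-parameter family which foliates a neighbourhood of the central circle.

Being balanced is an intrinsic condition, so these foliations agree under a change of base point. Parametrizing the curves with constant speed and period one, we obtain local circle actions without fixed points, defined up to sign. They form a Seifert fibration of the union of the orbits which meet $O_i'$. Orienting its fibres is the same as orienting the loops $a_x$.

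Since $M_i$ is orientable, the exceptional fibres are isolated. If the fibres could not be oriented, their orientation would be reversed along some simple closed curve in the regular part of the base. The preimage of that curve would be an embedded Klein bottle in $M_i$, which is impossible. This proves the claim, and we fix an orientation.

\emph{Step 4: the character.} Let $\sigma$ be an essential loop in $X_i^+$ of length at most $\ell_i$. Let $\gamma$ be the corresponding element of the pseudogroup at its base point. Any limit of $\gamma$ fixes $0$, so $\gamma^m\to\id$. By (F) and \eqref{eq:cyclic},
\[
\gamma^m=a^k,\qquad k\neq0,\quad|k|\,\|a\|\to0.
\]
Define $\beta(\sigma)=k/m$, and put $\beta=0$ on inessential loops. By Steps 2 and 3, $\beta$ is invariant under homotopies through loops of length at most $\ell_i$. It is nonzero on every essential one.

For additivity it suffices to show that two such elements $\gamma,\gamma'$ at the same point commute. By Step 2, $\gamma a\gamma^{-1}=a^{\pm1}$. The sign is positive, because $\gamma$ commutes with $a^k$. The same holds for $\gamma'$. So the limits of $\gamma$ and $\gamma'$ are rotations fixing $0$ and the vector $Z(0)$, and they commute. By \eqref{eq:cyclic}, $\gamma\gamma'\gamma^{-1}=a^j\gamma'$ with $|j|\,\|a\|\to0$. Raise this to the power $m$. Since $\gamma'^m$ is a power of $a$, we get $a^{jm}=\id$, and hence $j=0$. Thus $\beta$ is an $\ell_i$-character on $X_i^+$.

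Finally, let $S\subset\partial X_i$ be a neck. If its collar contains no essential loop of length at most $\ell_i$, then $E(S)=0$ and $\beta$ vanishes there. Otherwise the collar lies in $O_i'$. The loops $a_x$ at its points then define a single nonzero class $[a]\in H_1(N(S);\R)$. The relation $\gamma^m=a^k$ holds by a homotopy inside a unit ball, so $[\sigma]=\beta(\sigma)[a]$ for every loop $\sigma$ in the collar of length at most $\ell_i$. Hence $\beta$ spans $E(S)$. So $X_i$ satisfies (c), a contradiction.
\end{proof}

\begin{remark}
By Theorem \ref{thm:main}, a complete three-dimensional flow cannot lose a curvature bound instantaneously. If $|\Rm|\leq\kappa$ at time $t_0$, then $|\Rm|\leq C\kappa$ until time $t_0+c/\kappa$, with universal constants. The dimension enters only through the construction of characters. In dimension four they may be missing. An example is an end $\R\times S^3$ whose cross-sections collapse to a segment along a dense subgroup of the standard torus, and our method says nothing about that case.
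\end{remark}

\end{document}
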